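\documentclass[10pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cts}{\mathrm{cts}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}

\title{Perfectoid points on covers of aspherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
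Let $X$ be a projective \'etale $K(\pi,1)$ over a complete algebraically closed extension of $\Q_p$. We prove that the universal cover of $X$ has perfectoid residue fields at all divisorial points of all subvarieties. The same holds for every profinite Galois cover whose group carries an ample class. The group need not be linear.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a complete algebraically closed extension of $\Q_p$ with residue field $k$, and let $X$ be a projective variety over $K$. A profinite quotient $G$ of $\pi_1(X)$ defines a tower of finite \'etale covers
\[X_\infty=\varprojlim_N X_N\longrightarrow X,\]
indexed by the open normal subgroups $N\subseteq G$. Blakestad, Gvirtz, Heuer, Shchedrina, Shimizu, Wear and Yao \cite{BGH} proved that the universal cover is perfectoid when $X$ is an abelian variety and, following Hansen, when $X$ is a curve of positive genus. These are the basic examples of aspherical varieties. The purpose of this article is to show that, at a dense set of points, asphericity alone forces the cover to be perfectoid.

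Let $x$ be a rank one point of $X^{\mathrm{an}}$, that is, an absolute value on the function field of a subvariety $Z\subseteq X$. We call $x$ \emph{divisorial} if the residue field of this absolute value has transcendence degree $\dim Z$ over $k$. Classical points are divisorial, and so are the generic points of the special fibres of normal models of any subvariety.

\begin{mainthm}\label{thm:main}
Suppose that the first Chern class of some ample line bundle on $X$ lies in the image of
\[H^2_{\cts}(G,\Q_p(1))\longrightarrow H^2_{\et}(X,\Q_p(1)).\]
Then the completed residue field of $X_\infty$ at every point above a divisorial point of $X^{\mathrm{an}}$ is perfectoid. In particular, this holds for the universal cover of every projective \'etale $K(\pi,1)$.
\end{mainthm}

The hypothesis is topological: it involves neither the absolute value of $K$ nor the reduction of $X$. It holds at every prime for an aspherical complex projective manifold whose fundamental group is good in the sense of Serre, and it passes to varieties that are finite over $X$.

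Earlier criteria concern $p$-adic Lie groups $G$ and start from Hodge-theoretic information. Rodr\'iguez Camargo \cite[Conjecture 3.3.5]{RC} proposed that perfectoidness is governed by the geometric Sen operator. Bellovin, Cai and Howe \cite{BCH} confirmed this over abelian varieties, while Qiu and Yu \cite{QY} found a perfectoid tower whose Sen operator degenerates at a point. The result closest to ours is due to He \cite{He}, who proved that a Lie tower has perfectoid residue fields wherever its Sen operator is injective. In Theorem~\ref{thm:main} the group may have no infinite Lie quotient, so that there is no Sen operator to work with. Over $\C$, the analogous problem is the conjecture of Liu, Maxim and Wang \cite[\S6]{LMW} that an aspherical projective manifold has Stein universal cover.

Like He's theorem, ours is a statement about residue fields. We do not prove that $X_\infty$ is a perfectoid space, as \cite{BGH} does for abelian varieties, and our method does not reach the non-divisorial points.

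The proof has three steps.
\begin{enumerate}
\item The residue field at $x$ fails to be perfectoid exactly when some non-zero derivation stays bounded in the tower. Call the space of these derivations $\cF$.
\item The space $\cF$ is the kernel of a rational differential form, and the line bundle spanned by this form is pseudo-effective (Theorem~\ref{thm:psef}).
\item The hypothesis yields a tower over the punctured cone of $X$ in which the Euler vector field is unbounded. Over $\C$, an integration by parts shows that this is compatible with (2) only if $\cF=0$.
\end{enumerate}
These steps occupy \S2, \S3 and \S4. The main work is in (2), where we produce sections of the line bundle as $p$-adic limits of traces of Wronskians. The idea of using the central extension defined by a polarisation goes back to Gromov \cite{Gromov}.

In \S5 we draw three consequences. The first extends to all varieties as above the fact behind \cite{BGH}, that $[p]$ factors through Frobenius modulo $p$. The second is a local form of the Stein property. The third concerns essential dimension:

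\begin{corollary}\label{cor:ed-intro}
Let $X$ be a complex projective \'etale $K(\pi,1)$ and let $p$ be any prime. Then all sufficiently deep finite \'etale Galois covers of $X$ are $p$-incompressible.
\end{corollary}

For $[p]$ on an abelian variety, Farb, Kisin and Wolfson \cite{FKW} proved $p$-incompressibility for large $p$, and Koll\'ar and Zhuang \cite{KZ} proved incompressibility for all $p$. Our corollary gives no bound on the depth.

\section*{Notation}
Varieties are integral. A valued field is an extension $E$ of $K$ with an absolute value extending that of $K$. We write $\O_E$, $\widetilde E$ and $\widehat E$ for its valuation ring, residue field and completion. Thus $\widehat E$ is perfectoid if and only if Frobenius is surjective on $\O_E/p$. Derivations are $K$-linear, and the norm of a derivation $v$ between valued fields is $\|v\|=\sup_{h\neq0}|v(h)|/|h|$. We put $\kappa=|p|^{-1/(p-1)}$, so that $|n!|\geq\kappa^{-n}$. The letter $c$ denotes positive constants that do not depend on the level $N$ and may change from line to line.

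\section{Derivations at divisorial points}

\subsection{Finite level}
Let $F$ be a function field of transcendence degree $d$ over $K$ with a divisorial absolute value $x$. If $t_1,\dots,t_d\in\O_F$ lift a transcendence basis of $\widetilde F/k$, then $x$ restricts to the Gauss norm on $K(t)$. Hence $|F^\times|=|K^\times|$, the field $\widetilde F$ is finitely generated over $k$, and every extension of $x$ to a finite extension of $F$ is divisorial. We will use the stability theorem \cite[Theorem 1.1]{Kuhlmann}, which gives
\begin{equation}\label{eq:stable}
[\widehat F:\widehat{K(t)}]=[\widetilde F:k(t)].
\end{equation}
By \emph{coordinates} for $F$ we mean elements $u_1,\dots,u_d\in\O_F$ lifting a separating transcendence basis of $\widetilde F/k$.

\begin{lemma}\label{l:coordinates}
Let $u_1,\dots,u_d$ be coordinates for $F$ and put $\partial_i=\partial/\partial u_i$.
\begin{enumerate}
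\item Every derivation $v$ from $F$ to a valued extension of $F$ has norm $\max_i|v(u_i)|$.
\item If $h\in\O_F$ and $|\partial_ih|\leq|p|$ for all $i$, then $h$ is a $p$-th power modulo $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:stable}, the ring $\O_{\widehat F}$ is finite \'etale over $\O_{\widehat{K(u)}}$, which is the completion of a localisation of $\O_K[u]$. So the $\partial_i$ preserve $\O_F$, and (1) follows from $v=\sum v(u_i)\partial_i$.

For the same reason, and since Frobenius is surjective on $\O_K/p$, we can write $h\equiv\sum h_\alpha^pu^\alpha$ modulo $p$, with $0\leq\alpha_i<p$. Modulo $p$, the operator $\prod_i(1-(u_i\partial_i)^{p-1})$ fixes $h$ and sends this sum to $h_0^p$.
\end{proof}

The next lemma is a form of the generic disc argument of Dwork and Robba \cite{DR}.

\begin{lemma}\label{l:taylor}
Let $E\subseteq E'$ be a finite extension of valued fields. Let $v$ be a derivation of $E'$ that preserves $E$ and has norm at most $\lambda>0$ on $E$. Suppose that $E'$ is generated over $E$ by elements $h$ with $|v^n(h)|=O(\lambda^n)$. Then $v$ has norm at most $\kappa\lambda$ on $E'$.
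\end{lemma}
\begin{proof}
The elements with $|v^n(h)|=O(\lambda^n)$ form a ring, which must be $E'$. For $0\leq R<1/\kappa\lambda$, the Gauss norm of the Taylor series
\[|h|_R=\max_{n\geq0}|v^n(h)/n!|\,R^n\]
is therefore an absolute value on $E'$. It restricts to the given one on $E$. There are only finitely many such absolute values, and $|h|_R$ is continuous in $R$. Hence $|h|_R=|h|$, and so $|v(h)|R\leq|h|$.
\end{proof}

\subsection{Galois towers}
Now let $F_\infty/F$ be a Galois extension with finite Galois subextensions $F_N$. Choose an extension of $x$ to $F_\infty$; any two choices are conjugate. Put $E=\widehat{F_\infty}$ and let $T$ be the $F$-vector space of derivations of $F$. An element $v\in T\otimes_FE$ extends uniquely to a derivation $F_\infty\to E$. We write $\|v\|_N$ for its norm on $F_N$ and $\|v\|_0$ for its norm on $F$. These norms increase as $N$ shrinks. Distances are measured with $\|\cdot\|_0$.

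Part (3) below is a variant of the differential criterion of Gabber and Ramero \cite[\S6.6]{GR}; see also \cite{He}.

\begin{proposition}\label{p:bounded}
There are an $\widehat F$-subspace $\cF\subseteq T\otimes_F\widehat F$ and real numbers $\epsilon_N\to0$ such that:
\begin{enumerate}
\item $\|v\|_N\leq c\|v\|_0$ for all $v\in\cF\otimes E$;
\item $\dist(v,\cF\otimes E)\leq\epsilon_N\|v\|_N$ for all $v\in T\otimes E$;
\item $E$ is perfectoid if and only if $\cF=0$.
\end{enumerate}
In particular, $\cF\otimes E$ is the set of $v$ for which $\|v\|_N$ is bounded.
\end{proposition}
\begin{proof}
By Lemma~\ref{l:coordinates}, each of the norms has an orthonormal basis. By the theory of elementary divisors there is a basis $e_{N,1},\dots,e_{N,d}$ of $T\otimes E$ that is orthonormal for $\|\cdot\|_N$ and orthogonal for $\|\cdot\|_0$. Order it so that $a_{N,i}=\|e_{N,i}\|_0$ decreases with $i$. Then
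\[a_{N,i}=\max_{\dim V=i}\ \min_{0\neq v\in V}\|v\|_0/\|v\|_N,\]
so $a_{N,i}$ decreases as $N$ shrinks. Let $r$ be the number of indices $i$ for which the limit is positive. Let $V_N$ be the span of $e_{N,1},\dots,e_{N,r}$ and put $a_N=a_{N,r+1}$, or $a_N=0$ if $r=d$. Then $a_N\to0$, and
\[\|v\|_N\leq c\|v\|_0\quad(v\in V_N),\qquad \dist(v,V_N)\leq a_N\|v\|_N\quad(v\in T\otimes E).\]
For $N'\subseteq N$ and $v\in V_{N'}$ we deduce $\|v\|_N\leq c\|v\|_0$ and $\dist(v,V_N)\leq ca_N\|v\|_0$. So the $V_N$ form a Cauchy net in the Grassmannian, and their limit $V$ satisfies (1) and (2) with $\epsilon_N=ca_N$.

Being the set of bounded vectors, $V$ is stable under the decomposition group. Its reduced echelon basis with respect to a basis of $T$ is thus invariant, and has entries in $\widehat F$ by the Ax--Sen--Tate theorem \cite{Ax}. This defines $\cF$.

Suppose that $\cF=0$ and let $h\in\O_{F_\infty}$. The map $v\mapsto v(h)$ is linear, so $|v(h)|\leq c\|v\|_0\leq c\epsilon_N\|v\|_N$ with $c$ depending on $h$. For small $N$, Lemma~\ref{l:coordinates} shows that $h$ is a $p$-th power in $\O_{F_N}/p$. Conversely, suppose that $E$ is perfectoid and that $v$ has finite norm $b$ on $F_\infty$. Every element of $\O_{F_\infty}$ has the form $g^p+pg'$ with $g,g'\in\O_{F_\infty}$. Hence $b\leq|p|b$ and $v=0$.
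\end{proof}

\section{Positivity of the conormal bundle}

In this section $X$ is a smooth projective variety of dimension $d$ with function field $F$, and $D\subseteq X$ is a simple normal crossings divisor. We fix a Galois extension $F_\infty/F$ that is unramified over $X\setminus D$, and a divisorial absolute value $x$ on $F$. Let $s$ be the codimension of $\cF$, and let $\omega\in\Omega^s_F\otimes_F\widehat F$ generate the top exterior power of the annihilator of $\cF$.

\begin{theorem}\label{thm:psef}
One can choose $\omega$ in $\Omega^s_F$. The saturated subsheaf $M\subseteq\Omega^s_X(\log D)$ that it spans is a pseudo-effective line bundle.
\end{theorem}

There is nothing to prove if $s=0$, so we assume $s\geq1$.

\subsection{Generators with bounded poles}
Put $B_N=F_N\otimes_F\widehat F=\prod_{y\mid x}\widehat{F_{N,y}}$, with the maximum norm. For an effective divisor $A$ on $X$, let $\Gamma_N(A)$ be the set of $h\in F_N$ such that $fh$ is integral over $\O_X$ for every local equation $f$ of $A$.

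\begin{lemma}\label{l:generators}
There is an effective divisor $A$ such that, for every $N$, the set $\Gamma_N(A)$ contains an orthonormal basis of $B_N$ over $\widehat F$.
\end{lemma}
\begin{proof}
Choose coordinates $t_1,\dots,t_d$ for $F$ and put $\delta=[F:K(t)]$ and $n=[F_N:K(t)]$. Let $P_N$ be the normalisation of $\PP^d$ in $F_N$ and let $V_m=H^0(P_N,\O(m))\subseteq F_N$. Explicitly, $h\in V_m$ if and only if the $j$-th coefficient of its characteristic polynomial over $K(t)$ is a polynomial of degree at most $jm$, for all $j$. We have $V_m\subseteq\Gamma_N(mA_0)$, where $A_0$ is the sum of the polar divisors of the $t_i$.

\emph{Step 1: a lower bound for $\dim V_m$.} There is a hypersurface $\Delta\subseteq\PP^d$, of degree $b$ say, outside which all the $P_N$ are \'etale over $\PP^d$. Let $\pi\colon Y\to\PP^d$ be a resolution of $P_N$. By the vanishing theorems of Grauert--Riemenschneider and Kawamata--Viehweg, $\pi_*\omega_Y(j)$ has no higher cohomology for $j>0$. So $\pi_*\omega_Y(d+1)$ is globally generated, by Castelnuovo--Mumford regularity \cite[\S1.8, \S4.3]{Laz}. As ramification is tame, we have $\pi_*\omega_Y\subseteq\pi_*\O_Y\otimes\omega_{\PP^d}(\Delta)$; this can be checked in codimension one. Hence $V_b$ contains a basis of $F_N$ over $K(t)$, and for $m\geq b$,
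\begin{equation}\label{eq:lower}
\dim_KV_m\geq n\binom{m-b+d}{d}.
\end{equation}

\emph{Step 2: the residues span a large subspace.} Let $R=\prod\widetilde{F_{N,y}}$, where $y$ runs over all extensions of the Gauss norm of $K(t)$, and give $F_N$ the maximum of these absolute values. By \eqref{eq:stable}, $R$ has dimension $n$ over $k(t)$, and a basis of $R$ lifts to an orthonormal basis of $F_N$ over $K(t)$. After clearing denominators, $V_m$ therefore embeds isometrically in some $K^e$ with its maximum norm. So $V_m$ has an orthonormal basis, and the image $\widetilde V_m\subseteq R$ of its unit ball has dimension $\dim_KV_m$ over $k$.

Let $g_1,\dots,g_{n'}\in\widetilde V_m$ be a basis of the $k(t)$-span of $\widetilde V_m$, and write elements $h\in\widetilde V_m$ as $\sum f_i(h)g_i$. Choose $a\in k^d$ at which all the rational functions $f_i(h)$ are regular. Suppose that, for some $h$, they all vanish at $a$ to order greater than $m$. The $g_i$ are integral over $k[t]$. So if $r=[\widetilde{F_{N,y}}:k(t)]$, the norm of the component $h_y$ vanishes at $a$ to order greater than $mr$. But this norm is a polynomial of degree at most $mr$. Thus $h=0$, and
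\begin{equation}\label{eq:upper}
\dim_k\widetilde V_m\leq n'\binom{m+d}{d}.
\end{equation}
By \eqref{eq:lower} and \eqref{eq:upper} we can fix $m$, independently of $N$, such that $n-n'<n/2\delta$.

\emph{Step 3: products of residues span everything.} Let $I$ be the set of $y$ above $x$. For $S\subseteq I$, let $R_S$ be the corresponding factor of $R$, and let $U_S\subseteq R_S$ be the $k(t)$-span of the image of $\widetilde V_m$. Since $\dim R_I\geq n/\delta$, we have $\dim U_I>\frac12\dim R_I$.

The same inequality holds for every non-empty $S$. Indeed, order $I$, and let $r_y$ be the dimension of the space of $y$-components of those elements of $U_I$ whose earlier components vanish. Then $\dim U_I=\sum_{y\in I}r_y$ and $\dim U_S\geq\sum_{y\in S}r_y$. The group $\Gal(F_N/F)$ preserves $U_I$ and acts transitively on $I$. Averaging over the translates of $S$ gives $\dim U_S\geq\frac{|S|}{|I|}\dim U_I>\frac12\dim R_S$.

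Suppose that a non-zero $k(t)$-linear form $\lambda$ on $R_I$ kills all products of two elements of $U_I$. Let $S$ be the set of factors on which $\lambda$ is non-zero. The pairing $(g,h)\mapsto\lambda(gh)$ is non-degenerate on $R_S$, and $U_S$ is totally isotropic. This contradicts the inequality above.

So $V_{2m}$ contains elements of norm at most one whose residues form a basis of $R_I$ over $\widetilde F$. By \eqref{eq:stable} they form an orthonormal basis of $B_N$. Take $A=2mA_0$.
\end{proof}

\subsection{Wronskians}
By a \emph{frame} we mean a tuple $v=(v_1,\dots,v_s)$ of commuting elements of $T$ with $\omega(v)\neq0$. The span of a frame is complementary to $\cF$. Frames exist, since $T$ has a commuting basis.

Fix $l\geq1$. There are $q=\binom{l+s}{s}$ multi-indices $\alpha\in\Z_{\geq0}^s$ with $|\alpha|\leq l$. We put
\[W_v(h_1,\dots,h_q)=\det\big(v_1^{\alpha_1}\cdots v_s^{\alpha_s}(h_j)\big)_{\alpha,j},\qquad w=\frac1s\sum_\alpha|\alpha|=\frac{ql}{s+1}.\]
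If $f$ and the entries of a matrix $Q\in\mathrm{GL}_s$ lie in a field on which the $v_i$ act, then
\begin{equation}\label{eq:wronskian}
W_v(fh_1,\dots,fh_q)=f^qW_v(h_1,\dots,h_q),\qquad W_{Qv}=\det(Q)^wW_v.
\end{equation}
In both cases the Leibniz rule changes the rows by a block triangular matrix. Its diagonal blocks are the scalar $f$ in the first case and the symmetric powers of $Q$ in the second. Note that elements of $T\otimes\widehat{F_N}$ act on $\widehat{F_N}$ by continuity.

The following lemma says that, high in the tower, $W_v$ depends on $v$ almost only through $\omega(v)$.

\begin{lemma}\label{l:wronskian}
Fix a frame $v$. There are numbers $\mu_N>0$ with the following properties.
\begin{enumerate}
\item For every frame $v'$ there is a constant $c$ such that, for small $N$ and all $h_1,\dots,h_q$ in the unit ball of $B_N$,
\[\big|(\omega(v)/\omega(v'))^w\,W_{v'}(h)-W_v(h)\big|\leq c\,\epsilon_N\,\mu_N^w.\]
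\item For small $N$ there are $h_1,\dots,h_q\in\Gamma_N(A)$ in the unit ball of $B_N$ with $|W_v(h)|\geq c_0\,\mu_N^w$, where $c_0=\prod_\alpha|\alpha!|$.
\end{enumerate}
\end{lemma}
\begin{proof}
The factors of $B_N$ are conjugate over $\widehat F$, so it suffices to work in the factor $\widehat{F_N}$. Choose coordinates $u_1,\dots,u_d$ for $F_N$. Let $\mu_N$ be the largest absolute value of an $s\times s$ minor of $(v_i(u_j))$, and number the $u_j$ so that it is attained on the first $s$ columns. Define $e=Qv$ by requiring $e_i(u_j)=\delta_{ij}$ for $j\leq s$. Then $|\det Q|=\mu_N^{-1}$, and $\|e_i\|_N=1$ by Cramer's rule. The $e_i$ lie in a fixed complement of $\cF$, so Proposition~\ref{p:bounded}(2) gives
\begin{equation}\label{eq:small}
\|e_i\|_0\leq c\epsilon_N.
\end{equation}

(1) Let $e'_i$ be the projection of $e_i$ along $\cF$ to the span of $v'$. By \eqref{eq:small} and Proposition~\ref{p:bounded}(1) we have $\|e'_i-e_i\|_N\leq c\epsilon_N$. Once this is at most one, $|W_{e'}(h)-W_e(h)|\leq c\epsilon_N$. Write $e'=Q'v'$. Since $\omega(e')=\omega(e)$, we have $\det Q'=\det Q\cdot\omega(v)/\omega(v')$. Now apply \eqref{eq:wronskian}.

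(2) Consider the monomials $u^\beta$ in $u_1,\dots,u_s$ with $|\beta|\leq l$. The matrix $(e^\alpha(u^\beta))$ is triangular with diagonal entries $\alpha!$, so its determinant has absolute value $c_0$. Write $u^\beta=\sum_ja_{\beta j}g_j$, where $(g_j)$ is the basis from Lemma~\ref{l:generators} and $a_{\beta j}\in\O_{\widehat F}$. By \eqref{eq:small}, the $e_i$ are $\O_{\widehat F}$-linear on $\O_{\widehat{F_N}}$ up to errors of size $c\epsilon_N$. Hence
\[\Big|e^\alpha(u^\beta)-\sum_ja_{\beta j}\,e^\alpha(g_j)\Big|\leq c\epsilon_N.\]
Once $c\epsilon_N<c_0$, the Cauchy--Binet formula yields $q$ of the $g_j$ on which $|W_e|\geq c_0$. Apply \eqref{eq:wronskian} again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:psef}]
Let $\mathcal W$ be the $K$-vector space of functions from the set of frames to $F$ spanned by
\[\Phi\colon v\longmapsto\Tr_{F_N/F}\big(h_0\,W_v(h_1,\dots,h_q)\big),\qquad h_0,\dots,h_q\in\Gamma_N(A),\]
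for all $N$. We begin with two properties of this space.

Let $Z\subseteq X$ be a prime divisor. A vector field that is a regular section of $T_X(-\log D)$ at the generic point of $Z$ preserves the integral closure of $\O_{X,Z}$ in $F_N$, because ramification is tame and confined to $D$. If a frame $v$ consists of such vector fields, then \eqref{eq:wronskian} gives
\begin{equation}\label{eq:poles}
\ord_Z\Phi(v)\geq-(q+1)\ord_ZA\qquad\text{for all }\Phi\in\mathcal W.
\end{equation}

Next, $\mathcal W$ is finite-dimensional. Let $\partial_1,\dots,\partial_d$ be a commuting basis of $T$. For any frame $v$, the operator $v^\alpha$ is an $F$-linear combination of the $\partial^\beta$ with $|\beta|\leq l$. So $\Phi$ depends linearly on the finitely many rational functions $\Tr(h_0\det(\partial^{\beta_i}h_j))$. The $\partial_i$ are global sections of $T_X(-\log D)(A')$ for some divisor $A'$, so the poles of these functions are bounded by a divisor independent of $N$ and of the $h_j$.

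We now claim that there are $\Phi\in\mathcal W$ and $f\in\widehat F^\times$ such that
\begin{equation}\label{eq:exact}
\Phi(v')=f\,\omega(v')^w\qquad\text{for all frames }v'.
\end{equation}
Fix a frame $v$ and consider the $K$-linear maps
\[\lambda_{v'}\colon\mathcal W\to\widehat F,\qquad\Phi\longmapsto(\omega(v)/\omega(v'))^w\,\Phi(v')-\Phi(v).\]
Their common kernel $\mathcal W_0$ is cut out by a finite set $\Sigma$ of frames. If the claim fails, then $\Phi(v)=0$ for all $\Phi\in\mathcal W_0$. As $K$ is complete and $\mathcal W/\mathcal W_0$ is finite-dimensional, it follows that
\begin{equation}\label{eq:norms}
|\Phi(v)|\leq c\max_{v'\in\Sigma}|\lambda_{v'}(\Phi)|\qquad\text{for all }\Phi\in\mathcal W.
\end{equation}
Take $N$ small and $h_1,\dots,h_q$ as in Lemma~\ref{l:wronskian}(2). The trace $B_N\to\widehat F$ has the same norm $\tau_N>0$ on every factor. So the linear form $g\mapsto\Tr(gW_v(h))$ has norm $\tau_N|W_v(h)|$, and this norm is attained at an element $h_0$ of the basis from Lemma~\ref{l:generators}. The resulting $\Phi$ satisfies
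\[|\Phi(v)|\geq c_0\,\tau_N\mu_N^w,\qquad|\lambda_{v'}(\Phi)|\leq c\,\epsilon_N\tau_N\mu_N^w\quad(v'\in\Sigma).\]
Since $\epsilon_N\to0$, this contradicts \eqref{eq:norms} and proves the claim.

For $l=1$ we have $w=1$. Replace $\omega$ by $f\omega$. Each non-zero coefficient of $\omega$ with respect to $\partial_1,\dots,\partial_d$ is its value on a frame, and so lies in $F$ by \eqref{eq:exact}. Thus $\omega\in\Omega^s_F$. The sheaf $M$ is reflexive of rank one, hence a line bundle, and $\omega$ is a rational section of it.

For arbitrary $l$, the element $f$ in \eqref{eq:exact} now lies in $F^\times$. At the generic point of a prime divisor $Z$, local coordinates provide a commuting basis of $T_X(-\log D)$. As $M$ is saturated, some $s$ elements of this basis form a frame $v$ such that $\ord_Z\omega(v)$ is the order along $Z$ of $\omega$ as a section of $M$. By \eqref{eq:poles} and \eqref{eq:exact},
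\[0\neq f\,\omega^{\otimes w}\in H^0\big(X,M^{\otimes w}((q+1)A)\big).\]
Finally $(q+1)/w\leq2(s+1)/l$ tends to zero as $l\to\infty$. So $M$ is pseudo-effective.
\end{proof}

\section{The case of aspherical varieties}

Let $X$ be smooth and projective of dimension $d\geq1$ with function field $F$, and let $L$ be a big and globally generated line bundle. Let $L^\times$ be the complement of the zero section in the total space of $L^{-1}$, so that sections of $L$ are functions on $L^\times$. Its function field is $F(z)$, where $z$ is any non-zero rational section of $L$. We write $\theta=z\,\partial/\partial z$ for the Euler vector field.

We compactify $L^\times$ to the $\PP^1$-bundle $\pi\colon P\to X$, with boundary $D$. Then $\Omega^s_P(\log D)=\pi^*\mathcal E^s$, where $\mathcal E^s$ is the vector bundle on $X$ of $\mathbb G_m$-invariant $s$-forms on $L^\times$.

\subsection{Invariant forms on the cone}
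The positivity used in the next proof is the one underlying Demailly's integrability theorem \cite{Dem02}.

\begin{lemma}\label{l:cone}
Let $s\leq d$, and let $M\subseteq\mathcal E^s$ be an invertible subsheaf that is pseudo-effective. Then contraction with $\theta$ vanishes on $M$.
\end{lemma}
\begin{proof}
By the Lefschetz principle we may work over $\C$. Then $M$ has a singular Hermitian metric with plurisubharmonic local weights \cite{Dem92}. If $\beta$ is a local generator of $M$ with squared norm $e^{-\varphi}$, the forms
\[\Theta=i^{s^2}e^{\varphi}\,\beta\wedge\bar\beta\]
glue to a $\C^\times$-invariant $(s,s)$-form on $L^\times$ with locally bounded coefficients.

Let $\rho=\log\sum|\sigma_j|^2$, where $(\sigma_j)$ is a basis of $H^0(X,L)$. This is a proper function on $L^\times$, and the action of $\C^\times$ changes it by additive constants. The form $\eta=i\partial\bar\partial\rho$ is pulled back from a semipositive form on $X$ that is positive on a dense open set.

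For a smooth real function $\psi$, put $\gamma=\partial\beta+\partial\psi\wedge\beta$. Then
\[i\partial\bar\partial\big(i^{s^2}e^\psi\beta\wedge\bar\beta\big)=e^\psi\big(i^{(s+1)^2}\gamma\wedge\bar\gamma+i\partial\bar\partial\psi\wedge i^{s^2}\beta\wedge\bar\beta\big).\]
If $\psi$ is plurisubharmonic, the product of this with $\eta^{d-s}$ is a non-negative top form. By local regularisation, $i\partial\bar\partial(e^{\lambda\rho}\Theta)\wedge\eta^{d-s}\geq0$ as a distribution for every $\lambda>0$.

The non-negative measures $\Theta\wedge\eta^{d-s+1}$ and $\Theta\wedge\eta^{d-s}\wedge i\partial\rho\wedge\bar\partial\rho$ are $\C^\times$-invariant. Their images under $\rho$ are therefore $a\,dr$ and $b\,dr$ for finite constants $a,b\geq0$. Test the inequality against $\chi(\rho)$, where $\chi\geq0$ is smooth, non-zero and compactly supported. We obtain
\[0\leq\int_{\mathbb R}e^{\lambda r}(a\chi'+b\chi'')\,dr=(\lambda^2b-\lambda a)\int_{\mathbb R}e^{\lambda r}\chi\,dr.\]
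Letting $\lambda\to0$ shows that $a=0$.

Locally write $\beta=\frac{dz}z\wedge\beta'+\beta''$, with $z$ a generator of $L$ and with $\beta',\beta''$ pulled back from $X$. Only the first summand contributes to $\Theta\wedge\eta^{d-s+1}$. The density of this measure is positive wherever $\beta'\neq0$, $\varphi>-\infty$ and $\eta$ is positive on $X$. Hence $\beta'=0$.
\end{proof}

\subsection{Towers over the cone}

\begin{proposition}\label{p:cone}
Let $F'_\infty/F(z)$ be a Galois extension that is unramified over $L^\times$. Suppose that the ramification indices of its finite subextensions along the zero section are divisible by arbitrarily high powers of $p$. Let $C_\infty$ be the algebraic closure of $F$ in $F'_\infty$. Then the completion of $C_\infty$ above any divisorial absolute value $x$ of $F$ is perfectoid.
\end{proposition}
\begin{proof}
Let $F'_N$ be a finite Galois subextension and put $C_N=C_\infty\cap F'_N$. Then $F'_N$ is the function field of a geometrically connected \'etale cover of $\mathbb G_m$ over $C_N$, of degree $e$ say. This cover has genus zero, with a single point above each of $0$ and $\infty$. Hence
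\[F'_N=C_N(\zeta),\qquad\zeta^e=az,\quad a\in C_N^\times.\]
Extend $x$ to $F(z)$ by the Gauss norm with $|z|=1$, which is divisorial, and extend it further to $F'_\infty$. After scaling $\zeta$ by an element of $K^\times$ we have $|\zeta|=|a|=1$. The residue of $\zeta$ is transcendental over $\widetilde{C_N}$, so $C_N(\zeta)$ carries the Gauss norm.

Apply Theorem~\ref{thm:psef} to $(P,D)$ and $F'_\infty$. We obtain $\cF$, its codimension $s\leq d+1$, a rational $s$-form $\omega$ and a pseudo-effective line bundle $M\subseteq\pi^*\mathcal E^s$.

For $u\in\O_K^\times$, the automorphism $z\mapsto uz$ extends to an isometry $\zeta\mapsto u^{1/e}\zeta$ of $F'_N$. It therefore preserves all the norms $\|\cdot\|_N$, and hence $\cF$ and the line spanned by $\omega$. Expand $\omega$ in a basis of invariant forms and scale it so that one coefficient equals $1$. All coefficients are then invariant under $\O_K^\times$, so they lie in $F$. Thus $M=\pi^*M_0$ for an invertible subsheaf $M_0\subseteq\mathcal E^s$. It is pseudo-effective, because a positive multiple of its class is $\pi_*(M\cdot H)$ with $H$ ample on $P$.

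On the other hand $\theta(\zeta)=\zeta/e$, so $\|\theta\|_N\geq|e|^{-1}$ is unbounded. Hence $\theta\notin\cF$, which means that the contraction of $\omega$ with $\theta$ is non-zero. Lemma~\ref{l:cone} forces $s=d+1$. So $\cF=0$, and the completion of $F'_\infty$ is perfectoid.

Finally let $h\in\O_{C_\infty}$. For some $N$ we have $h=g^p+pg'$ with $g,g'\in\O_{C_N(\zeta)}$. Write $g$ and $g'$ as quotients of elements of $\O_{C_N}[\zeta]$ whose denominators have non-zero reduction. Evaluating at an element of $\O_K$ at which these reductions do not vanish shows that $h$ is a $p$-th power in $\O_{C_N}/p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $x$ be a divisorial absolute value on the function field $F$ of a subvariety $Z$. We may assume $\dim Z\geq1$. Replace $X$ by a projective resolution of $Z$, and $G$ by the image of its fundamental group. The residue field in question is then the completion of the Galois extension $F_\infty/F$ with group $G$.

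A suitable power $L$ of the pullback of the ample bundle is big and globally generated, and $c_1(L)\in H^2_{\et}(X,\Z_p(1))$ is the image of a class $\xi\in H^2_{\cts}(G,\Z_p(1))$. Let
\[1\to\Z_p(1)\to G'\to G\to1\]
be the central extension defined by $\xi$. As $L$ is trivial on $L^\times$, the class $\xi$ dies in $H^2_{\et}(L^\times,\Z_p(1))$. The group $H^2_{\cts}(\pi_1(L^\times),\Z_p(1))$ injects into this one: this holds with finite coefficients, and it passes to the limit because the groups $H^1$ with finite coefficients are finite. So $\pi_1(L^\times)\to G$ lifts to a continuous homomorphism $\sigma\colon\pi_1(L^\times)\to G'$.

The kernel of the surjection $\pi_1(L^\times)\to\pi_1(X)$ is topologically generated by a loop $\gamma$ around the zero section, and $\sigma(\gamma)\in\Z_p(1)$. If $\sigma(\gamma)$ were trivial, then $\sigma$ would factor through $\pi_1(X)$ and $c_1(L)$ would vanish. This is impossible, as $L$ is big. So $\sigma(\gamma)$ generates an open subgroup of $\Z_p(1)$.

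Proposition~\ref{p:cone} therefore applies to the extension $F'_\infty/F(z)$ cut out by $\sigma$. The group $\Gal(C_\infty/F)$ is the quotient of the image of $\sigma$ by this open subgroup, so it maps onto $G$ with finite kernel. Thus $C_\infty=F_1F_\infty$ for a finite extension $F_1/F$, and $\widehat{C_\infty}$ is perfectoid.

Suppose that $\widehat{F_\infty}$ is not perfectoid. By Proposition~\ref{p:bounded} and the first assertion of Theorem~\ref{thm:psef}, some non-zero $v\in T$ has finite norm on $F_\infty$. Let $\lambda$ bound its norms on $F_\infty$ and on $F_1$. Lemma~\ref{l:taylor}, applied to $F_1\subseteq F_1F_N$ for all $N$, shows that $v$ has norm at most $\kappa\lambda$ on $C_\infty$. This contradicts Proposition~\ref{p:bounded}(3) for $C_\infty$.

If $X$ is an \'etale $K(\pi,1)$ and $G=\pi_1(X)$, the map in the statement is an isomorphism. This gives the last assertion.
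\end{proof}

\begin{remark}
For the universal cover, the hypothesis holds as soon as $c_1(L)$ modulo $p^n$ dies on some finite \'etale cover for every $n$, by the Hochschild--Serre spectral sequence. For other towers this weaker condition does not suffice. An elliptic curve with good ordinary reduction has a $\Z_p$-tower that is \'etale over the special fibre. The degree of an ample bundle becomes divisible by every power of $p$ in this tower, but the residue field above the generic point of the special fibre stays imperfect.
\end{remark}

\section{Applications}

Throughout this section, $X$ and $G$ satisfy the hypothesis of Theorem~\ref{thm:main}, and $X$ is normal of dimension $d$ with function field $F$. Both the hypothesis and the function field are preserved under normalisation.

\subsection{Frobenius}
For an abelian scheme over $\O_K$, the map $[p^n]$ is \'etale on the generic fibre and factors through the $n$-fold Frobenius on the special fibre. Covers of this kind exist without any group structure.

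\begin{corollary}
Let $x$ be a divisorial absolute value on $F$ and let $n\geq1$. For small $N$ and every extension of $x$ to $F_N$, we have $\widetilde F\subseteq(\widetilde{F_N})^{p^n}$.

In particular, suppose that $X$ has a smooth projective model $\mathfrak X$ over $\O_K$, and let $\mathfrak X_N$ be its normalisation in $X_N$. Then for small $N$, the normalisation of every irreducible component of $\mathfrak X_{N,k}$ maps to $\mathfrak X_k$ through its $n$-fold relative Frobenius.
\end{corollary}
\begin{proof}
The residue field of a perfectoid field is perfect, and $\widetilde F$ is finitely generated over $k$. This proves the first statement. For the second, take for $x$ the generic point of $\mathfrak X_k$. The function fields of the components are the fields $\widetilde{F_N}$, and the factorisation extends from the generic point by normality.
\end{proof}

\subsection{Stein property}
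The following is a local counterpart of the vanishing theorem in \cite[\S5.2]{BGH}.

\begin{corollary}
Let $x$ be a divisorial absolute value on $F$ and let $\Lambda$ be a discrete $p$-power torsion Galois module over $\widehat F$. Then $\varinjlim_NH^i(\widehat{F_N},\Lambda)=0$ for all $i\geq2$.
\end{corollary}
\begin{proof}
The colimit is the Galois cohomology of the perfectoid field $\widehat{F_\infty}$. By \cite[Theorem 3.7]{Scholze}, this field has the same absolute Galois group as its tilt. A field of characteristic $p$ has $p$-cohomological dimension at most one.
\end{proof}

\subsection{Essential dimension}
Recall that $X_N\to X$ is \emph{$p$-incompressible} if there is no finite extension $F'/F$ of degree prime to $p$ such that the $F'$-algebra $F_N\otimes_FF'$ descends to a subfield of transcendence degree less than $d$ over $K$. Corollary~\ref{cor:ed-intro} follows from the next statement by normalising and choosing an isomorphism $\C\cong\C_p$.

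\begin{corollary}
For small $N$, the cover $X_N\to X$ is $p$-incompressible.
\end{corollary}
\begin{proof}
Fix a divisorial absolute value $x$ on $F$. By Theorem~\ref{thm:main} we have $\cF=0$, so $\|v\|_0\leq\epsilon_N\|v\|_N$. By Lemma~\ref{l:coordinates}, this inequality holds for derivations with values in any valued extension of $F_N$. Take $N$ with $\epsilon_N<1/\kappa$.

Suppose that $[F':F]$ is prime to $p$ and that $F_N\otimes_FF'$ descends to $F''\subseteq F'$ of transcendence degree less than $d$. Some extension of $x$ to $F'$ has local degree prime to $p$. Its residue extension is separable, so coordinates for $F$ are also coordinates for $F'$. Choose a non-zero derivation $v$ of $F'$ that kills $F''$. Its norm on $F'$ is then $\|v\|_0$.

A compositum $F_NF'$ is generated over $F'$ by elements algebraic over $F''$, and $v$ kills these. Extend the absolute value to $F_NF'$. Lemma~\ref{l:taylor} gives $\|v\|_N\leq\kappa\|v\|_0<\|v\|_N$, a contradiction.
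\end{proof}

\end{document}
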